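\documentclass[10pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{conjecture}[equation]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}
\def\Q{{\bf Q}}\def\Z{{\bf Z}}\def\B{{\bf B}}\def\PP{{\bf P}}\def\HH{{\bf H}}
\def\so{{\mathscr O}}\def\sd{{\mathscr D}}\def\sff{{\mathscr F}}\def\se{{\mathscr E}}
\def\su{{\mathscr U}}\def\sx{{\mathscr X}}\def\sy{{\mathscr Y}}\def\sP{{\mathscr P}}
\def\si{{\mathscr I}}\def\scc{{\mathscr C}}
\def\rg{{\rm R}\Gamma}\def\dr{{\rm dR}}\def\crr{{\rm cr}}\def\hk{{\rm HK}}
\def\Prim{{\rm Prim}}\def\kbar{\overline{k}}
\newcommand{\tube}[1]{\mathopen{]}#1\mathclose{[}}

\begin{document}
\title[Tubes of projective varieties]{Fundamental group and $p$-adic cohomology of tubes of projective varieties}
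\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $Z\subset\PP^N$ be a geometrically connected projective variety of positive dimension in characteristic $p$, and let $T$ be its tube, an open subset of the $p$-adic projective space. We prove that $T$ and $Z$ have the same geometric \'etale fundamental group, $p$-part included, and that convergent isocrystals on $Z$ form the full subcategory of vector bundles on $T$ that admit a connection. For smooth $Z$ over a finite field, we compute the coherent and the $p$-adic pro-\'etale cohomology of $T$ in the Lefschetz range. Both are determined by the primitive crystalline cohomology of $Z$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
This paper studies the $p$-adic topology of a family of partially proper varieties that are neither proper nor Stein.

\subsection{Statement of the main theorems}
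Let $k$ be a perfect field of characteristic $p$, let $K=W(k)[1/p]$, and let $C$ be the completion of an algebraic closure of $K$. The {\em tube} of a closed subscheme $Z\subset\PP^N_k$ is the open subspace $T=\tube{Z}$ of $\PP^{N,\rm an}_K$ formed by the points that specialize into $Z$. Every residue class of $T_C$ is an open polydisc, and so has a huge supply of wild \'etale coverings and of nontrivial connections. Our first theorem implies that none of these extends to $T_C$.

\begin{theorem}{\rm (Coverings and isocrystals)}\label{main1}
Let $Z\subset\PP^N_k$ be closed, geometrically connected, and of positive dimension. Let $T$ be its tube. Then:
\begin{enumerate}
\item Specialization is an isomorphism
$$\pi_1^{\text{\rm \'et}}(T_C)\xrightarrow{\ \sim\ }\pi_1^{\text{\rm \'et}}(Z_{\kbar}).$$
\item Every connection on a vector bundle on $T$ is integrable and convergent, and every $\so_T$-linear map between bundles with connection is horizontal. Hence the forgetful functor
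$$\{\text{convergent isocrystals on }Z/K\}\to\{\text{vector bundles on }T\}$$
is fully faithful, and its essential image consists of the bundles with trivial Atiyah class.
\end{enumerate}
\end{theorem}

\begin{remark}
(i) The variety $Z$ can be singular or reducible, and it need not lift to characteristic $0$. If it has a smooth lift $X\subset\PP^N_K$, the theorem identifies Grothendieck's specialization map with the map induced by the inclusion $X\subset T$. Tubes of smaller radius interpolate between the two groups (Proposition \ref{radius}).

(ii) That the $\ell$-adic cohomology ($\ell\neq p$) and the de Rham cohomology of a tube depend only on $Z$ is due to Berkovich \cite{Ber96} and Berthelot \cite{Bert}. Those statements are local on $Z$. Theorem \ref{main1} is not: for the tube of a point it is contradicted by the covering $y^p=1+z$ and by the connection $d+dz$. For the same reason it fails if $\PP^N$ is replaced by an arbitrary smooth projective ambient scheme. For the tame fundamental group of rigid spaces, see \cite{AHLS}.
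\end{remark}

Assume now that $k$ is finite and that $Z$ is smooth of dimension $d$. Let $L$ be the hyperplane class and, for $0\leq m\leq d$, let $\Prim^m\subset H^m_{\crr}(Z):=H^m_{\crr}(Z/W(k))[1/p]$ be the primitive part. Put $\Prim^m=0$ for $m<0$. For a $\varphi$-module $P$ over $K$, set
$$\HH^1(P):=(P\otimes_K\B_{\dr})\big/\big(P\otimes_K\B^+_{\dr}+(P\otimes_K\B_{\crr})^{\varphi=1}\big).$$

\begin{theorem}{\rm (Cohomology)}\label{main2}
Let $k$ be finite, and let $Z\subset\PP^N_k$ be closed, smooth and geometrically connected, of dimension $d$ with $0<d<N$. Let $T$ be its tube. Then:
\begin{enumerate}
\item For $i<d$, we have $\Prim^i\xrightarrow{\sim}H^i(T,\so)$ and, for every vector bundle $\sff$ on $\PP^N_K$,
$$\bigoplus\nolimits_a H^a(\PP^N_K,\sff)\otimes_K\Prim^{i-a}\xrightarrow{\ \sim\ }H^i(T,\sff).$$
\item For $n\leq d$, the Hodge filtration on $H^n_{\dr}(T)\simeq H^n_{\crr}(Z)$ is given by $F^j=L^jH^{n-2j}_{\crr}(Z)$.
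\item For $n\leq d$, there is a Galois equivariant exact sequence
$$0\to\bigoplus_{j\geq0}\HH^1(\Prim^{n-1-2j})(-j)\to H^n_{\text{\rm pro\'et}}(T_C,\Q_p)\to\bigoplus_{j\geq 0}H^{n-2j}_{\text{\rm \'et}}(Z_{\kbar},\Q_p)(-j)\to0.$$
\end{enumerate}
\end{theorem}

Thus the slope $0$ part of $\Prim^m$ contributes in degree $m$, while its positive slopes contribute in degree $m+1$, through a Banach--Colmez space $\HH^1(\Prim^m)$ of $C$-dimension $\frac m2\dim\Prim^m$.

\begin{example}\label{cubic}
If $Z\subset\PP^2$ is a supersingular cubic, then $T_C$ has no nontrivial $\Z/p$-covering and $H^1_{\text{pro\'et}}(T_C,\Q_p)=0$, although $H^1_{\dr}(T)$ has dimension $2$. If $Z$ is an abelian variety of dimension $d\geq2$, then $H^1(T,\so)$ is the whole of $H^1_{\crr}(Z)$, of dimension $2d$.
\end{example}

\begin{remark}
(i) The duality for curves of Colmez--Gilles--Nizio{\l} \cite{CGN} has been extended, in derived form, to all smooth partially proper varieties \cite{CGN2,Li}; see \cite{ALBM,LNRZ} for coefficients. The groups themselves are known explicitly mainly for proper and for Stein varieties \cite{CDN,CN5}. Our starting point was the formula recalled in \cite{CGN}, due to \cite{AGN}, according to which $H^1_c$ of a Stein curve sees only the slope $0$ part of Hyodo--Kato cohomology. When $Z$ is a hypersurface, the complement of $T$ is an affinoid, and Theorem \ref{main2} is closely related to the description of its compactly supported cohomology in \cite{AGN}. For a general $Z$ no such reduction is available.

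(ii) Colmez--Nizio{\l}--Shao \cite{CNS} recently disproved the $C_{\rm st}$-conjecture of \cite{CN5} using families over a disc. Our computation shows that it fails for $T$ whenever the Betti numbers of $Z$ differ from those of $\PP^d$ (Remark \ref{cst}).

(iii) Claims (1) and (2) of Theorem \ref{main2} are $p$-adic counterparts of theorems of Ogus \cite{Og1,Og2} on formal neighborhoods in characteristic $0$, which go back to Barth \cite{Barth}. The use of the Euler sequence and of hard Lefschetz comes from there. The vanishing theorem behind them is close in spirit to the $\sd^\dagger$-affinity of projective space proved by Huyghe \cite{Huy}.
\end{remark}

\subsection{The proof of Theorems \ref{main1} and \ref{main2}}
Both proofs exploit the positivity of the tangent bundle of $\PP^N$.

$\bullet$ {\em Lifting and moving curves.} After composition with a power of Frobenius, a curve in $Z$ lifts to a projective curve in $T$, of fixed genus and of arbitrarily large degree. This use of Frobenius is borrowed from Mori \cite{Mori}. The lifted curve can be moved inside $T$ so that one of its points stays fixed while another sweeps out a whole residue class.

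$\bullet$ {\em Rigidity.} Because the curve is proper, the monodromy picked up by the moving point is conjugate to that of the fixed point, hence is trivial. This is the argument familiar from the study of fundamental groups through families of subvarieties, as in \cite{Kol}. It shows that coverings and connections are trivial on residue classes. The maximum principle and descent then give Theorem \ref{main1}.

$\bullet$ {\em Vanishing.} We show that $H^i(T,\so(-a))=0$ for $i<d$ and $a\geq 1$, whether or not Kodaira vanishing holds on $Z$. This determines the Hodge filtration, and the basic comparison theorem of Colmez--Nizio{\l} then gives the pro-\'etale cohomology.

\subsection{Conjectural description of $\Q_p$-local systems}
These results fall short of a complete description of the tube. We do not compute its cohomology in degrees $>d$. Also, Theorem \ref{main1} describes the $\Z_p$-local systems on $T_C$, but not the $\Q_p$-local systems without a lattice, which exist already on $\PP^N$. It suggests the following statement, which we do not prove.

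\begin{conjecture}
Let $Z$ be as in Theorem \ref{main1} and smooth. A $\Q_p$-local system on $T$ with one crystalline stalk is associated with a convergent $F$-isocrystal on $Z$.
\end{conjecture}

\subsubsection*{Notation and conventions}
We write $W=W(k)$ and $\breve K=W(\kbar)[1/p]$. Topological statements about analytic spaces refer to their Berkovich spaces. A {\em covering} is a finite \'etale morphism. It is {\em split} if it is a disjoint union of copies of the base. If $\sP$ is a product of projective spaces and $V$ is a subscheme of its special fiber, $\tube V$ denotes the tube of $V$ in $\sP$. For a formal scheme $\su$, we denote by $\su_\eta$ its generic fiber. In Sections \ref{curves}--\ref{isoc}, $Z$ is as in Theorem \ref{main1}.

\section{Curves in tubes}\label{curves}
In this section $C'$ is any complete algebraically closed extension of $K$, with residue field $k'$.

\subsection{Lifting curves}
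\begin{lemma}\label{lift}
Let $x\in T(C')$. There is an integer $g$ with the following property. For every $a$, there are a smooth connected projective curve $X$ of genus $g$ over $C'$, a morphism $f:X\to T_{C'}$ with $\deg f^*\so(1)>a$, and points $u,v\in X(C')$, such that $f(u)=x$ and the reductions of $f(u)$ and $f(v)$ are distinct.
\end{lemma}
\begin{proof}
Let $z\in Z(k')$ be the reduction of $x$. It is not an isolated point of $Z_{k'}$, so it lies in the image of a nonconstant map $f_0:X_0\to Z_{k'}$ from a smooth connected projective curve. Let $g$ be the genus of $X_0$. Composing $f_0$ with the relative Frobenius $X_0^{(1/p^n)}\to X_0$ does not change the genus and multiplies the degree by $p^n$. So we may assume that $M_0:=f_0^*\so(1)$ has degree $>\max(a,2g-2)$.

The ring $\so_{C'}$ is henselian and the moduli stacks of smooth pointed curves are smooth. Hence $X_0$ lifts to a smooth projective curve $\sx$ over $\so_{C'}$. The points of $X_0$ lift as well, so $M_0$ lifts to a line bundle $M$. Since $H^1(X_0,M_0)=0$, the $N+1$ sections that define $f_0$ lift to sections of $M$. These generate $M$ and define a lift $f:\sx\to\PP^N$ of $f_0$. Its generic fiber maps into $T_{C'}$.

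Let $u$ lift a point of $f_0^{-1}(z)$ and let $v$ lift a point outside $f_0^{-1}(z)$. Composing $f$ with an element of ${\rm GL}_{N+1}(\so_{C'})$ that reduces to the identity, we can arrange that $f(u)=x$.
\end{proof}

\subsection{Rigidity}
\begin{proposition}\label{rigid}
Let $z\in Z(k')$. Then:
\begin{enumerate}
\item Every covering of $T_{C'}$ is split over $\tube z$.
\item Every vector bundle with integrable connection on $T_{C'}$ has a basis of horizontal sections over $\tube z$.
\end{enumerate}
\end{proposition}
\begin{proof}
Apply Lemma \ref{lift} to a lift of $z$. Choose homogeneous coordinates over $\so_{C'}$ in which $f(u)=[1:0:\dots:0]$ and $f(v)=[0:1:0:\dots:0]$. For $s$ in the open unit polydisc $D$ of dimension $N$, put
$$g_s[x_0:\dots:x_N]=[x_0:x_1+s_1x_0:\dots:x_N+s_Nx_0].$$
Since $g_s$ reduces to the identity, we get a morphism
\begin{equation}\label{family}
\Phi:D\times X\to T_{C'},\qquad \Phi(s,y)=g_sf(y).
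\end{equation}
It equals $f$ on $\{0\}\times X$, it is constant on $D\times\{v\}$, and it maps $D\times\{u\}$ isomorphically onto $\tube z$. Sections of a covering and horizontal sections of a connection are determined by their value at $0$. So it suffices to construct them over each closed polydisc $S={\rm Sp}\,A\subset D$ centered at $0$.

(1) Let $Y$ be a covering. By relative GAGA \cite{Kopf}, the restriction of $\Phi^*Y$ to $S\times X$ comes from a covering of the scheme ${\rm Spec}\,A\times_{C'}X$. As $X$ is proper and $A$ is noetherian, the fundamental group of this scheme is $\pi_1({\rm Spec}\,A)\times\pi_1(X)$ \cite[X, Cor.\,1.7]{SGA1}. Therefore the restrictions of $\Phi^*Y$ to $S\times\{u\}$ and to $S\times\{v\}$ are isomorphic. The second one is split.

(2) Let $E$ be the bundle and let $M={\mathscr Hom}({\rm pr}_X^*f^*E,\Phi^*E)$, a bundle with integrable connection on $S\times X$. Its de Rham cohomology relative to $S$ is a perfect complex of $A$-modules, compatible with base change. The cohomology modules carry the Gauss--Manin connection, hence are projective. In particular, the module $H$ in degree $0$ has fiber $H^0(\{s\}\times X,M)^{\nabla=0}$ at each $s\in S(C')$.

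Restriction to $S\times\{v\}$ is a horizontal map $H\to M|_{S\times\{v\}}$. It is injective because $X$ is connected, and its target is a trivial connection. A subconnection of a trivial connection is trivial, so $H$ is trivial. Thus the identity of $f^*E$, which lies in the fiber of $H$ at $0$, extends to a horizontal map ${\rm pr}_X^*f^*E\to\Phi^*E$. This map is an isomorphism at one point, hence everywhere. We conclude by restricting it to $S\times\{u\}$.
\end{proof}

\section{\'Etale coverings}
We prove here claim (1) of Theorem \ref{main1}. In this section, varieties in characteristic $p$ are taken over $\kbar$ and tubes over $C$.

\subsection{Two local lemmas}
\begin{lemma}\label{taylor}
Let $S$ be a reduced affinoid over $C$ and let $D$ be an open polydisc centered at $0$. Let $Y\to S\times D$ be a covering that is split over $\{s\}\times D$ for all $s\in S(C)$. Then every section of $Y$ over $S\times\{0\}$ extends uniquely to $S\times D$. Moreover, $Y$ is the pullback of its restriction $Y_0$ to $S\times\{0\}$.
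\end{lemma}
\begin{proof}
Uniqueness holds because $D$ is connected. Write $S={\rm Sp}\,A$, let $D_r\subset D$ be the closed polydisc of radius $r$, and let ${\rm Sp}\,B$ be the part of $Y$ above $S\times D_r$. By \'etaleness, a section $\sigma$ over $S\times\{0\}$ extends to a map of $\so(S\times D_r)$-algebras
$$B\to A[[z]],\qquad b\mapsto\sum\nolimits_nb_nz^n.$$
For $s\in S(C)$, the series $\sum b_n(s)z^n$ is the pullback of $b$ by the section over $\{s\}\times D_r$ that passes through $\sigma(s)$. By Cauchy's inequalities, $|b_n|_{\sup}\,r^{|n|}\leq|b|_{\sup}$. Since $A$ is reduced, the sup norm defines its topology. Hence these series converge on $S\times D_{r'}$ for all $r'<r$, and $\sigma$ extends there. Letting $r$ and $r'$ grow proves the first claim. The second follows by applying it to the covering ${\rm Isom}({\rm pr}_S^*Y_0,Y)$.
\end{proof}

\begin{lemma}\label{good}
Let $\su={\rm Spf}\,R$ be a smooth affine formal scheme over $\so_C$. A covering $Y\to\su_\eta$ that is split over the tube of every closed point is the generic fiber of a covering of $\su$.
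\end{lemma}
\begin{proof}
We may assume that $\su$ is connected. Let $n$ be the degree of $Y$ and let $B$ be its ring of power-bounded functions. Since $C$ is algebraically closed, $B$ is finite over $R$ \cite[6.4.1]{BGR}. Let $\widetilde R$, $\widetilde B$ be the reductions modulo the maximal ideal of $\so_C$. The sup norm of $b\in B$ can be read off from its characteristic polynomial, and the norm of $R$ is multiplicative. So $|rb|=|r||b|$ for $r\in R$, and $\widetilde B$ is a torsion-free $\widetilde R$-module. Its rank is at most $n$, since elements with independent reductions are independent.

The tubes in $Y$ of the closed points of ${\rm Spec}\,\widetilde B$ are connected, by Bosch \cite[Satz 6.1]{Bosch}. The hypothesis therefore gives exactly $n$ points above each closed point $z$ of ${\rm Spec}\,\widetilde R$. Over the henselization at $z$, the algebra $\widetilde B$ is then a product of $n$ nonzero torsion-free algebras. Each has rank $1$, hence is equal to the base by normality. So $\widetilde B$ is \'etale of degree $n$ over $\widetilde R$.

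Let $R'$ be the finite \'etale $R$-algebra that lifts $\widetilde B$. Hensel's lemma gives a map $R'\to B$, which is surjective by Nakayama's lemma. Both sides have rank $n$, so it is an isomorphism.
\end{proof}

\subsection{Tubes of smooth varieties}
Let $V$ be a closed subscheme of a product $\sP$ of projective spaces. A covering $V'\to V$ lifts uniquely to the formal completion of $\sP_{W(\kbar)}$ along $V$. Its generic fiber is a covering $\tube{V'}\to\tube V$.

We call a covering $Y$ of $\tube V$ {\em residually split} if it is split over $\tube z$ for all $z\in V(\kbar)$. We then write $Y_z$ for the set of its sheets above $\tube z$. The covering $\tube{V'}$ is residually split, and its set of sheets above $\tube z$ is the fiber $V'_z$.

\begin{proposition}\label{smooth}
If $V$ is smooth, $V'\mapsto\tube{V'}$ is an equivalence from coverings of $V$ to residually split coverings of $\tube V$.
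\end{proposition}
\begin{proof}
Both categories satisfy Zariski descent on $V$. Along a small affine open $U\subset V$, the formal completion of $\sP$ is the product of a smooth lift $\su$ of $U$ with a formal polydisc. So $\tube U\simeq\su_\eta\times D$ for an open polydisc $D$, and $\tube{U'}\simeq\su'_\eta\times D$ for each covering $U'$ of $U$ with lift $\su'$. This gives $\pi_0(\tube{U'})=\pi_0(U')$ for all $U'$, which implies full faithfulness. Essential surjectivity follows from Lemmas \ref{taylor} and \ref{good}.
\end{proof}

\subsection{Proof of Theorem \ref{main1}(1)}
By Proposition \ref{rigid}, all coverings of $T_C$ are residually split. For smooth $Z$ the claim now follows from Proposition \ref{smooth}.

In general, choose a surjection $h:V\to Z$ with $V\subset\PP^M$ smooth and projective \cite{dJ}, and embed $V$ in $\PP^N\times\PP^M$ by the graph of $h$. The projection $\pi:\tube V\to T_C$ is open, being the restriction of $\PP^N\times\PP^M\to\PP^N$ to an open subset. It is surjective, since the reduction of a point of $T(C')$ lifts to $V(k')$.

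$\bullet$ {\em Descent of morphisms.} We will use two facts.
\begin{itemize}
\item[(a)] Let $B'\to B$ be a proper surjection of schemes of finite type over $\kbar$, and let $B_1,B_2$ be coverings of $B$. A family of maps $B_{1,b}\to B_{2,b}$, $b\in B(\kbar)$, comes from a morphism as soon as its pullback to $B'$ does.
\item[(b)] Let $Y_1,Y_2$ be coverings of $T_C$. A family of maps $Y_{1,z}\to Y_{2,z}$, $z\in Z(\kbar)$, comes from a morphism as soon as its pullback to $\tube V$ does.
\end{itemize}
In both cases let $I$ be the fiber product of the two coverings. The graph $\Gamma$ of the morphism upstairs is open and closed in the pullback of $I$. Whether a rational point lies in $\Gamma$ depends only on its image in $I$. The images in $I$ of $\Gamma$ and of its complement cover $I$. They are closed in case (a) and open in case (b). If they met, they would share a rational point, and the fiber above it would contain rational points both in $\Gamma$ and outside $\Gamma$. So they are disjoint, and the image of $\Gamma$ is the graph of the required morphism.

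$\bullet$ {\em Full faithfulness.} A morphism $\tube{Z_1}\to\tube{Z_2}$ induces maps on the sets of sheets, and these determine it. By Proposition \ref{smooth}, their pullback to $V$ comes from a morphism. By (a), they come from a unique morphism $Z_1\to Z_2$.

$\bullet$ {\em Essential surjectivity.} Let $Y$ be a covering of $T_C$. By Proposition \ref{smooth}, $\pi^*Y=\tube{V'}$ for a covering $V'\to V$ with fibers $V'_w=Y_{h(w)}$. The identity maps of the sets $Y_z$ identify the fibers of the two pullbacks of $V'$ to $V\times_ZV$. We claim that this family comes from a morphism.

Choose a surjection $V_2\to V\times_ZV$ with $V_2\subset\PP^{M'}$ smooth and projective, and embed $V_2$ in $\PP^N\times\PP^M\times\PP^M\times\PP^{M'}$. The two projections $\tube{V_2}\to\tube V$ have the same composite with $\pi$. So the two pullbacks of $\tube{V'}$ to $\tube{V_2}$ are canonically isomorphic. By Proposition \ref{smooth}, this isomorphism comes from one over $V_2$, and (a) proves the claim.

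The cocycle condition holds on fibers, so we have a descent datum. It is effective by \cite[IX, Th.\,4.12]{SGA1}. We get a covering $Z'\to Z$ and bijections $Z'_z\simeq Y_z$ whose pullback to $\tube V$ comes from an isomorphism. By (b), $\tube{Z'}\simeq Y$.

Thus $Z$ and $T_C$ have equivalent categories of coverings, as required.\qed

\subsection{Tubes of smaller radius}
Suppose that $Z$ is the special fiber of a smooth closed subscheme $\sx\subset\PP^N_W$, and let $X=\sx_C$. For $0<\rho\leq1$, let $T_\rho\subset T_C$ be the locus where the local equations of $\sx$ have absolute value $<\rho$. Let $B(x,\rho)$ be the open ball of center $x$ and radius $\rho$ in $\PP^N_C$.

\begin{proposition}\label{radius}
Restriction of coverings from $T_\rho$ to $X$ is fully faithful. Its essential image consists of the coverings that are split over $X\cap B(x,\rho)$ for all $x\in X(C)$.
\end{proposition}
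\begin{proof}
Let $x\in X(C)$. Form the family \eqref{family} with a curve mapping to $X$ that joins $x$ to a point with a different reduction. Its part $|s|<\rho$ maps into $T_\rho$. The proof of Proposition \ref{rigid} then shows that every covering of $T_\rho$ is split over $B(x,\rho)$. Locally on $\sx$, the space $T_\rho$ is the product of $X$ with an open polydisc of radius $\rho$. So Lemma \ref{taylor} gives full faithfulness.

Conversely, let $Y\to X$ be split over all balls of radius $\rho$. By Lemma \ref{taylor}, the identity of $Y$ extends to an isomorphism ${\rm pr}_1^*Y\simeq{\rm pr}_2^*Y$ on the neighborhood of radius $\rho$ of the diagonal of $X\times X$. Two local retractions $r,r'$ of $T_\rho$ onto $X$ as above are at distance $<\rho$ from each other. We thus get isomorphisms $r^*Y\simeq r'^*Y$ that are the identity on $X$. They satisfy the cocycle condition by uniqueness, and define the extension of $Y$.
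\end{proof}

\section{Convergent isocrystals}\label{isoc}
We prove here claim (2) of Theorem \ref{main1}.

\subsection{Integrability and full faithfulness}
\begin{lemma}\label{noforms}
Let $E$ be a vector bundle on $T$ with a connection, not assumed integrable. Then $H^0(T,E\otimes\Omega^j)=0$ for $j\geq1$.
\end{lemma}
\begin{proof}
Since $\Omega^j$ embeds into a sum of copies of $\so(-j)$, it suffices to show that a section of $E(-j)$ vanishes at every $x\in T(C)$. Let $r$ be the rank of $E$. Take $f:X\to T_C$ as in Lemma \ref{lift}, with $a=(r-1)\max(0,2g-2)$.

The bundle $f^*E$ is algebraic and has a connection. So it has degree $0$, and so does every subbundle stable under the connection. A proper nonzero step $E_i$ of its Harder--Narasimhan filtration has positive degree. Hence the $\so_X$-linear map $E_i\to(f^*E/E_i)\otimes\Omega^1_X$ is nonzero, and consecutive slopes differ by at most $2g-2$. All the slopes of $f^*E$ are therefore $\leq a$. It follows that $f^*(E(-j))$ has negative slopes, and so has no nonzero section.
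\end{proof}

The curvature of a connection on $E$ lies in $H^0(T,{\mathscr End}(E)\otimes\Omega^2)$. The derivative of a linear map $E\to E'$ between bundles with connection lies in $H^0(T,{\mathscr Hom}(E,E')\otimes\Omega^1)$. Both groups vanish by the lemma.

\subsection{Convergence}
By \cite[2.2, 2.3]{Bert}, a convergent isocrystal on $Z/K$ is a vector bundle with integrable connection on $T$ whose Taylor isomorphism converges on the tube of $Z$ in $\PP^N\times\PP^N$. It remains to check this condition for an arbitrary integrable connection $E$.

Work on a standard affine chart, with coordinates $t_1,\dots,t_N$, and let $g_1,\dots,g_e\in W[t]$ lift equations of $Z$. For $\lambda<1$ in $p^{\Q}$, let $V_\lambda$ be the affinoid $\{|t_i|\leq1,\ |g_j|\leq\lambda\}$. Over this chart, the tube of $Z$ in $\PP^N\times\PP^N$ is the union of the sets $\{(t,t+h):t\in V_\lambda,\ |h|\leq\lambda\}$. So we have to show that, for $m\in E(V_\lambda)$,
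\begin{equation}\label{conv}
\big\|\tfrac{1}{n!}\partial^nm\big\|\,\lambda^{|n|}\to0\quad\text{as }|n|\to\infty.
\end{equation}
The affinoid $V_\lambda$ is reduced and $E(V_\lambda)$ is a direct summand of a free module. Hence it suffices to check \eqref{conv} at each of the finitely many points $y$ of the Shilov boundary of $V_\lambda$.

Let $C'$ be a completed algebraic closure of the residue field of $y$, and let $x\in V_\lambda(C')$ be the corresponding point. The closed polydisc of center $x$ and radius $\lambda$ is contained in $V_{\lambda,C'}$. By Proposition \ref{rigid}, $E$ has a horizontal basis on it. The coordinates of $m$ in this basis are analytic functions on the polydisc, and their Taylor coefficients at $x$ are the coordinates of $\frac1{n!}\partial^nm(x)$. This gives \eqref{conv} and completes the proof of Theorem \ref{main1}.\qed

\section{Coherent cohomology}
From now on $k$ and $Z$ are as in Theorem \ref{main2}. In this section we prove its first two claims.

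\subsection{A vanishing theorem}
The partial derivatives with respect to the homogeneous coordinates are first order differential operators $\partial_j:\so(m)\to\so(m-1)$. They satisfy Euler's identity
\begin{equation}\label{euler}
\sum\nolimits_jx_j\partial_j=m\quad\text{on }\so(m).
\end{equation}
These operators and this identity extend to $M(m)$ for any module with connection $M$.

\begin{proposition}\label{vanish}
We have $H^i(T,\so(-a))=0$ for $i<d$ and $a\geq1$.
\end{proposition}
\begin{proof}
Let $\si\subset\so_{\PP^N_k}$ be the ideal of $Z$, let ${\rm Fr}$ be the absolute Frobenius of $\PP^N_k$, and let $Z_n={\rm Fr}^{-n}(Z)$. This is a local complete intersection of dimension $d$. Let $\sd_n$ be the $p$-adically completed divided power envelope of $Z_n$ in $\PP^N_W$. It is $p$-torsion free \cite[2.3.3]{BBM} and it has a connection.

(i) {\em Large twists.} If $y=(y_1,\dots,y_{N-d})$ are local equations of $Z_n$, then $\sd_n/p$ is locally free over $\so_{Z_{n+1}}$, with basis the divided powers $y^{[p\alpha]}$. The basis elements with $|\alpha|\leq m$ span the $m$-th step of the conjugate filtration. This filtration is globally defined, and its graded pieces are the divided powers $\Gamma^m(\scc)$ of the vector bundle $\scc=({\rm Fr}^{n+1})^*(\si/\si^2)$ on $Z_{n+1}$; see \cite[Lemma 3.42]{Bhatt}.

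Let $\omega$ be the dualizing sheaf of $Z_{n+1}$. By Serre duality,
$$H^i(Z_{n+1},\Gamma^m(\scc)(-a))^*\simeq H^{d-i}(Z_{n+1},{\rm Sym}^m(\scc^\vee)\otimes\omega(a)).$$
Since $Z$ is smooth, its normal bundle is a quotient of the tangent bundle of $\PP^N$. So $\scc^\vee$ is generated by global sections, say $e$ of them, and $\bigoplus_m{\rm Sym}^m(\scc^\vee)\otimes\omega$ is a coherent sheaf on $Z_{n+1}\times{\bf A}^e$. Serre vanishing over ${\bf A}^e$ provides $a_0(n)$ such that the groups above vanish for $i<d$, $a\geq a_0(n)$, and all $m$. Passing to the union of the filtration, and then to the limit modulo powers of $p$, we get $H^i(\sd_n(-a))=0$ for $i<d$ and $a\geq a_0(n)$.

(ii) {\em All negative twists.} For $a\geq1$, identity \eqref{euler} shows that multiplication by $a$ on $H^i(\sd_n(-a))$ factors through $H^i(\sd_n(-a-1))^{N+1}$. By descending induction,
\begin{equation}\label{pdvan}
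H^i(\sd_n(-a))[1/p]=0\qquad(i<d,\ a\geq1,\ n\geq0).
\end{equation}

(iii) {\em Passage to the tube.} Let ${\rm Spf}\,A$ be an intersection of standard affine charts of the $p$-adic completion of $\PP^N_W$, and let $g_1,\dots,g_e\in A$ lift generators of $\si$. Let $B_n$ be the $p$-adic completion of $A[g_1^{p^n}/p,\dots,g_e^{p^n}/p]$, and let $D_n$ be the sections of $\sd_n$ over ${\rm Spf}\,A$. We have maps of $A$-algebras
$$B_{n+1}\to D_n\to B_n.$$
The first sends $g_j^{p^{n+1}}/p$ to $(p-1)!\,(g_j^{p^n})^{[p]}$. The second exists because the ideal $pB_n$ has divided powers. Their composites are the transition maps, so the pro-systems $\{D_n[1/p]\}$ and $\{B_n[1/p]\}$ are isomorphic.

The affinoids ${\rm Sp}\,B_n[1/p]$ exhaust the part of $T$ above ${\rm Spf}\,A$, and the restriction maps have dense image. So this part is quasi-Stein, its ring of functions is $\lim_nD_n[1/p]$, and ${\rm R}^1\lim_nD_n[1/p]=0$. Taking \v Cech complexes, we obtain
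$$\rg(T,\so(-a))\simeq{\rm R}\lim\nolimits_n\big(\rg(\sd_n(-a))[1/p]\big).$$
The proposition now follows from \eqref{pdvan}.
\end{proof}

\subsection{The Hodge filtration}
By definition, $H^n_{\dr}(T)$ is the rigid cohomology of $Z$. It is isomorphic to $H^n_{\crr}(Z)$, compatibly with products and with pullback from $\PP^N$ \cite[Prop.\,1.9]{Bert2}. By hard Lefschetz \cite{KM}, for $n\leq d$ the map $L^j:H^{n-2j}_{\crr}(Z)\to H^n_{\crr}(Z)$ is injective and $H^n_{\crr}(Z)=\bigoplus_jL^j\Prim^{n-2j}$.

\begin{proposition}\label{hodge}
For $n\leq d$ and $j\geq0$, the map $H^n(T,\Omega^{\geq j})\to H^n_{\dr}(T)$ is injective, with image $L^jH^{n-2j}_{\dr}(T)$.
\end{proposition}
\begin{proof}
Let $V=H^0(\PP^N_K,\so(1))$. The exterior powers of the Euler sequence are
$$0\to\Omega^i\to\Lambda^iV\otimes\so(-i)\to\Omega^{i-1}\to0\qquad(i\geq1).$$
Up to sign, their connecting maps are the products with the class of $L$ in $H^1(\PP^N,\Omega^1)$. For $j\geq1$, the cone of $L:\Omega^{\geq j-1}[-2]\to\Omega^{\geq j}$ thus has a finite filtration with graded pieces $\Lambda^iV\otimes\so(-i)[-i]$, $i\geq j$. By Proposition \ref{vanish}, its cohomology on $T$ vanishes in degrees $\leq d$. So $H^{n-2}(T,\Omega^{\geq j-1})\to H^n(T,\Omega^{\geq j})$ is bijective for $n\leq d$. By induction, $L^j$ is an isomorphism from $H^{n-2j}_{\dr}(T)$ to $H^n(T,\Omega^{\geq j})$, and hard Lefschetz gives the result.
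\end{proof}

This proves claim (2) of Theorem \ref{main2}.

\subsection{Proof of Theorem \ref{main2}(1)}
For $i<d$, Proposition \ref{hodge} in degrees $i$ and $i+1$ gives
$$H^i(T,\so)\simeq H^i_{\dr}(T)/LH^{i-2}_{\dr}(T)\simeq\Prim^i.$$

$\bullet$ {\em Line bundles.} Fix $i<d$ and put $M_m=H^i(T,\so(m))$. The sum $M=\bigoplus_mM_m$ is a graded module over the Weyl algebra in $x_0,\dots,x_N$, and it vanishes in negative degrees. In particular the $\partial_j$ kill $M_0$, so the map $K[x]\otimes_KM_0\to M$ commutes with them. Its kernel and cokernel vanish in degrees $\leq 0$ and satisfy \eqref{euler}. By induction on the degree, both are zero.

$\bullet$ {\em Vector bundles.} Choose a map $\Pi:=\bigoplus_{m<d}\Prim^m[-m]\to\rg(T,\so)$ that induces the isomorphisms above. Let $Q(\sff)$ be the cone of the product map
$$\rg(\PP^N_K,\sff)\otimes_K\Pi\to\rg(T,\sff).$$
It suffices to show that $Q(\sff)$ is concentrated in degrees $\geq d$. For $\so(m)$ with $m\geq0$, we have just proved it. For $m<0$, it follows from Proposition \ref{vanish}, since the source is in degrees $\geq N>d$.

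Every bundle $\sff$ fits into an exact sequence $0\to\sff\to{\mathscr G}\to\sff'\to0$, with ${\mathscr G}$ a sum of line bundles and $\sff'$ a vector bundle. So, if $Q$ takes all vector bundles to degrees $\geq e$ for some $e<d$, it takes them to degrees $\geq e+1$. We conclude by induction, starting from $e=-1$.\qed

\section{Pro-\'etale cohomology}
In this section we prove claim (3) of Theorem \ref{main2}.

\subsection{The basic comparison theorem}
We use the following results of Colmez--Nizio{\l} \cite{CN4,CN5}; see also the summary in \cite[Sec.\,1.1]{CGLN}.
\begin{enumerate}
\item Hyodo--Kato cohomology $\rg_{\hk}$ of smooth rigid varieties over $C$, with coefficients in $\breve K$, is obtained by \'etale descent from the rational log-crystalline cohomology of the special fibers of semistable formal schemes $\sy$. It agrees with the latter on $\sy_\eta$. There is a natural quasi-isomorphism $\rg_{\hk}\widehat\otimes_{\breve K}C\simeq\rg_{\dr}$.
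\item Let $X$ be smooth and partially proper over $K$, with finite dimensional de Rham cohomology. There are natural Galois equivariant isomorphisms
$$\iota:H^m_{\hk}(X_C)\otimes_{\breve K}\B^+_{\dr}\simeq H^m_{\dr}(X)\otimes_K\B^+_{\dr}$$
and Galois equivariant exact sequences
\begin{equation}\label{basic}
{\rm HK}^{n,n-1}\xrightarrow{\iota}{\rm DR}^{n,n-1}\to H^n_{\text{pro\'et}}(X_C,\Q_p(n))\to{\rm HK}^{n,n}\xrightarrow{\iota}{\rm DR}^{n,n},
\end{equation}
where
\begin{align*}
{\rm HK}^{n,m}&=(H^m_{\hk}(X_C)\otimes_{\breve K}\B^+_{\rm st})^{N=0,\varphi=p^n},\\
{\rm DR}^{n,m}&=H^m((\rg_{\dr}(X)\widehat\otimes_K\B^+_{\dr})/F^n).
\end{align*}
\end{enumerate}

\subsection{The Hyodo--Kato term}
\begin{lemma}\label{hk}
Let $V$ be a smooth closed subscheme of a product $\sP$ of projective spaces over $k$. There is a Frobenius and Galois equivariant isomorphism $H^m_{\crr}(V)\otimes_K\breve K\simeq H^m_{\hk}(\tube V_C)$, natural in the pair $(V,\sP)$. The monodromy operator is zero.
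\end{lemma}
\begin{proof}
Let $U\subset V_{\kbar}$ be an affine open contained in an affine chart of $\sP$. Let $\sy$ be a semistable formal scheme with a map $\sy_\eta\to\tube U$. The coordinates of the chart are power-bounded on $\sy_\eta$, so the map extends to $\sy$. The special fiber of $\sy$ is reduced, hence maps to $U$. Pullback and descent give a natural map
$$\rg_{\crr}(U/W(\kbar))[1/p]\to\rg_{\hk}(\tube U),$$
compatible with Frobenius and with the zero monodromy on the source. By Zariski descent, it suffices to show that it is a quasi-isomorphism for small $U$.

We may assume that $\tube U\simeq\su_\eta\times D$, as in Proposition \ref{smooth}. Restriction to $\su_\eta\times\{0\}$ is a quasi-isomorphism on de Rham cohomology, by the Poincar\'e lemma for the open polydisc. Since $\breve K$ is a topological direct summand of $C$, it is one on Hyodo--Kato cohomology too. The composite map to $\rg_{\hk}(\su_\eta)$ is the quasi-isomorphism in (1) above.
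\end{proof}

Taking Galois invariants in $\iota$ now gives natural isomorphisms $\iota:H^m_{\crr}(V)\simeq H^m_{\dr}(\tube V)$. For $V=Z$ and $m\leq d$, they respect the subspaces $L^jH^{m-2j}$. Indeed, on both sides and for $1\leq j\leq m/2$, this subspace is the image of
$${\rm Ker}\big(H^m(-\times\PP^N)\to H^m(-\times\PP^{j-1})\big)$$
under pullback by the graph of the inclusion in $\PP^N$. By Proposition \ref{hodge}, the filtered $\varphi$-module attached to $T$ in degree $m\leq d$ is therefore
\begin{equation}\label{filt}
\bigoplus\nolimits_jL^j\Prim^{m-2j},
\end{equation}
where the $j$-th summand has Frobenius $p^j\varphi$ and a single filtration jump, at $j$.

\subsection{The de Rham term}
\begin{lemma}\label{drterm}
For $X=T$, the map $(H^m_{\dr}(T)\otimes_K\B^+_{\dr})/F^n\to{\rm DR}^{n,m}$ is injective for $m\leq d$ and bijective for $m<d$.
\end{lemma}
\begin{proof}
Represent $R=\rg_{\dr}(T)$ and its filtration by \v Cech complexes of Fr\'echet spaces. Choose a continuous $K$-linear splitting $\B^+_{\dr}/t^n\simeq\bigoplus_{a<n}Ct^a$ of the $t$-adic filtration. It identifies the projection $R\widehat\otimes_K\B^+_{\dr}/t^n\to(R\widehat\otimes_K\B^+_{\dr})/F^n$ with the sum of the maps $(R\to R/F^{n-a}R)\widehat\otimes_KC$.

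For $m\leq d$, the maps $H^m(F^jR)\to H^m(R)$ are injections of finite dimensional spaces, by Proposition \ref{hodge}. In a degree where a complex of Fr\'echet spaces has finite dimensional cohomology, the boundaries are closed and cohomology commutes with $\widehat\otimes_KC$. The lemma follows from the long exact sequences.
\end{proof}

\subsection{Proof of Theorem \ref{main2}(3)}
Let $n\leq d$. For $m\leq n$, consider the map
$$\beta_m:{\rm HK}^{n,m}\to(H^m_{\dr}(T)\otimes_K\B^+_{\dr})/F^n.$$
By \eqref{basic} and Lemma \ref{drterm}, we have an exact sequence
\begin{equation}\label{short}
0\to{\rm Coker}\,\beta_{n-1}\to H^n_{\text{pro\'et}}(T_C,\Q_p(n))\to{\rm Ker}\,\beta_n\to0.
\end{equation}
By \eqref{filt}, $\beta_m$ is the sum over $j$ of the maps
\begin{equation}\label{piece}
(P\otimes_K\B^+_{\crr})^{\varphi=p^s}\to P\otimes_K\B^+_{\dr}/t^s,\qquad P=\Prim^{m-2j},\ s=n-j.
\end{equation}

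Let $\se(P)$ be the vector bundle on the Fargues--Fontaine curve attached to $P$ \cite{FF}. Its slopes are the opposites of those of $P$, and its $H^1$ is $\HH^1(P)$. The map \eqref{piece} is obtained by taking global sections in
$$0\to\se(P)\otimes\Q_p(s)\xrightarrow{t^s}\se(P)\otimes\so(s)\to P\otimes_K\B^+_{\dr}/t^s\to0.$$
The slopes of $P$ lie in $[0,m-2j]\subset[0,s]$, so the middle term has no $H^1$. Hence the cokernel of \eqref{piece} is $\HH^1(P)(s)$, and its kernel is $(P\otimes_K\breve K)^{\varphi=1}(s)$.

The multiples of $L$ have slopes $\geq1$. So, for $i\leq d$,
$$(\Prim^i\otimes_K\breve K)^{\varphi=1}=(H^i_{\crr}(Z)\otimes_K\breve K)^{\varphi=1}=H^i_{\text{\'et}}(Z_{\kbar},\Q_p),$$
the last equality by \cite[II.5]{Ill}. Substituting in \eqref{short} and twisting by $\Q_p(-n)$ completes the proof.\qed

\begin{remark}\label{cst}
The $C$-dimension of $\HH^1(\Prim^m)$ is the sum of the slopes of $\Prim^m$. It equals $\frac m2\dim\Prim^m$, because $\Prim^m$ is self-dual up to a Tate twist by $m$. Hence ${\rm Coker}\,\beta_n\neq0$ if $1\leq n\leq d$ and $\Prim^n\neq0$. The $C_{\rm st}$-conjecture in degree $n$ implies that $\beta_n$ is surjective \cite[Sec.\,3]{CNS}. So it can hold for $T$ only if $Z$ has the Betti numbers of $\PP^d$.
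\end{remark}

\end{document}
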